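\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}

\title{Polynomial GCD in Polylogarithmic Depth\\ and Almost Linear Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}

\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\softO}{\widetilde O}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ren}{Ren}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Split}{Split}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\maketitle

\begin{abstract}
The greatest common divisor of two polynomials can be computed with
almost linear work, and it can be computed in polylogarithmic parallel
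time. Whether one algorithm can do both has been an open problem.

We give a deterministic algorithm of depth $(\log n)^{O(1)}$ and work
$n^{1+o(1)}$ for inputs of degree at most $n$. It applies to all fields of
characteristic zero or greater than $n$ and, counting bit operations, to
all finite fields. It also returns B\'ezout coefficients, the resultant
and the squarefree decomposition.

The tools are Graeffe transforms, jets in a formal parameter, and a
renormalization that keeps degrees bounded along a Newton iteration.
\end{abstract}

\tableofcontents

\section{Introduction}

Euclid's algorithm is among the oldest in use, and its polynomial version
underlies much of computer algebra. It has been accelerated in two
directions, which have so far been incompatible.

The half-GCD method of Knuth, Sch\"onhage and Moenck takes
$n(\log n)^{O(1)}$ field operations in degree $n$
\cite[Chapter 11]{GG}. But its second recursive call must wait for the
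first, so its depth is at least linear.

Borodin, von zur Gathen and Hopcroft \cite{BGH} reached depth
$O(\log^2 n)$ in 1982, with polynomial work. Structured linear algebra
brings the work down to about $n^2$ at polylogarithmic depth; see
\cite{BP}. Andrews and Wigderson \cite{AW}, and then Bhattacharjee et
al.\ \cite{BKRRSS}, obtained constant depth with unbounded fan-in, again
with polynomial work. For integer inputs, Reif \cite{REIF} gave a
parallel method with nearly linearly many operations on long numbers. It
depends on the sizes of the coefficients, and is not an algorithm over an
abstract field.

Andrews, Kumar and Rai \cite{AKR} recently singled out the problem of
achieving polylogarithmic depth and work $n^{1+o(1)}$ together. They state
such a bound for border complexity, where the answer is only obtained as
a limit, with the degree of the GCD supplied in advance. They also ask
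whether that degree can be found within the same bounds. We answer both
questions, with exact algorithms, for fields of zero or large
characteristic and for finite fields.

A related method is the Tangent Graeffe Iteration of Malajovich and
Zubelli \cite{MZ}, a numerical root finder. It replaces a perturbation by
a jet, renormalizes after each step to prevent growth, and reads at the
corners of a Newton diagram the information that root squaring had lost.
Our jets and renormalization loosely resemble the first two devices, and
our tangent formula is an algebraic counterpart of the third. The algorithm has three
parts:

\begin{itemize}
\item Arbitrary points are treated as jets based at a grid. A Newton
iteration doubles the order of the jets, and a renormalization keeps the
degrees from growing with it. This makes Graeffe transforms computable
in parallel.
\item The tangent of the transform at a corner identifies the common
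roots of two polynomials.
\item Multiplicities are recovered by differentiation. In characteristic
$p$ this is combined with a recursion whose $p$ branches are independent.
\end{itemize}

Several ingredients are borrowed. Deforming an input to a convenient
point, and setting the parameter to $1$ at the end, is Strassen's device
\cite{STRASSEN}. Replacing high monomials by equivalent polynomials of
low degree is the reshaping of Neiger, Rosenkilde and Solomatov
\cite{NRS}; see also \cite{HL}. In those papers the replacements are
precomputed, whereas here they must be found within the bounds on work
and depth. The reduction of composition to evaluation in many variables
is that of Kedlaya and Umans \cite{KU}. The passage from composition to
characteristic polynomials follows \cite{SHOUP,BFSS}, with lifting as in
\cite{BGPS}; it was applied to tangent Graeffe transforms in \cite{GHL}.
Building a GCD by filtering roots and thresholding their multiplicities
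is the plan of \cite{AW}.

\subsection{Main Result}

\begin{definition}
A {\em circuit} over a commutative ring has constants and gates
$+,-,\times$ with two inputs. An {\em arithmetic network} over a field
\cite{GATHEN} may also use divisions by nonzero elements, tests for zero,
Boolean gates, and selection between two values according to a bit.
The {\em size}, or work, is the number of gates. The {\em depth}, or
parallel time, is the length of a longest path.
\end{definition}

\begin{definition}
A family of circuits or networks, indexed by a degree bound $n$, is
{\em economical} if it has
\[
 \text{size } \ n\,2^{O(\sqrt{\log n\,\log\log n})}
 \qquad\text{and depth } \ (\log n)^{O(1)} .
\]
\end{definition}

\begin{theorem}\label{main}
Let $K$ be a field of characteristic zero or greater than $n$. There is
an economical arithmetic network over $K$ that, given monic
$f,g\in K[x]$ of degree at most $n$, computes
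\begin{enumerate}
\item $\gcd(f,g)$ and its degree;
\item polynomials $U,V$ with $Uf+Vg=\gcd(f,g)$;
\item the resultant $\Res(f,g)$;
\item the squarefree decomposition of $f$.
\end{enumerate}
The constants in the bounds do not depend on $K$.
\end{theorem}

\begin{theorem}\label{finite}
Let $K=\mathbb F_q$ be any finite field, presented as
$\mathbb F_p[\xi]/(\varphi)$. The same outputs are computed by a Boolean
circuit of size
\[
 n\,2^{O(\sqrt{\log n\,\log\log n})}(\log q)^{O(1)}
\]
and depth $(\log nq)^{O(1)}$. In particular, they have economical
arithmetic networks over each fixed finite field.
\end{theorem}

No randomness and no genericity assumption are used. The construction is
explicit. The case that we do not settle is that of arithmetic networks
over an infinite field of characteristic $0<p\le n$.

\subsection{What the Graeffe Transform Gives; Three Obstacles}

Let $h$ be monic, with roots $\alpha_1,\dots,\alpha_k$ in an algebraic
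closure, repeated according to multiplicity. For a polynomial $u$, put
\[
 \G(h,u)(y)=\prod_{i=1}^k\bigl(y-u(\alpha_i)\bigr),
 \qquad
 \Tr(u)=\sum_{i=1}^k u(\alpha_i).
\]
These are the characteristic polynomial and the trace of multiplication
by $u$ modulo $h$. Graeffe's root squaring is the case $u=x^2$, and we
call $\G$ the {\em Graeffe transform} in general. (Tschirnhaus's name is
also used.) Since $\Res(h,u)=(-1)^k\G(h,u)(0)$, the transform decides
whether $h$ and $u$ are coprime. Three obstacles separate this remark
from our theorems.

The first is cost. The transform reduces to modular composition, that is,
to computing $F(u)\bmod h$. The best published algebraic bound for the
latter is $O(n^{1.343})$, for generic inputs \cite{NSSV}. The almost
linear method of \cite{KU} works over finite fields and rings, and the
Graeffe method of Kinoshita and Li \cite{KL} treats the modulus $x^n$.
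Section~\ref{renorm} therefore builds the parallel subroutine that we
need.

The second obstacle is that the transform forgets which root went where.

\begin{example}
Let $h=(x-1)(x-2)$. For both $u=x-1$ and $u=2-x$ we have
$\G(h,u)=y(y-1)$. The two GCDs are different.
\end{example}

The third is that it does not see the order of vanishing of $u$.

\begin{example}
We have $\G(x^3,x)=\G(x^3,x^2)=y^3$, while the GCDs are $x$ and $x^2$.
\end{example}

These two losses are repaired in Sections~\ref{transform}
and~\ref{multiplicities}, respectively.

\subsection{Conventions}

Logarithms are in base $2$, and $\softO$ hides polylogarithmic factors.
Over any commutative ring, the following {\em standard operations} in
degree $n$ have circuits of size $\softO(n)$ and depth $(\log n)^{O(1)}$:
multiplication, inversion of a truncated series with constant term $1$,
division by a monic polynomial, univariate evaluation at $n$ points, and
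interpolation at constant nodes with invertible differences. They follow
from \cite{CK} by Newton iteration and product trees; see \cite{BP} and
\cite[Chapters 8--10]{GG}.

In a network, a polynomial is stored in an array whose length is fixed by
a degree bound. Its actual degree and its order at $0$ are found by zero
tests. A shift by an amount given in binary takes $O(\log n)$ rounds of
selections. So the standard operations remain available when degrees
depend on the input.

We shall often run many economical subroutines side by side. If their
degree bounds are $O(n)$ and add up to $\softO(n)$, the whole is
economical. So is a sequence of $(\log n)^{O(1)}$ such rounds.

\section{Renormalizing Jets of Points}
\label{renorm}

\subsection{Main Statements}

\begin{proposition}\label{prop:eval}
Let $m\ge1$, let $d\ge2$ be a power of two, and set
\[
 N=d^m,\qquad P=md,\qquad s=\lceil\log P\rceil+1 .
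\]
Let $R$ be a commutative ring containing constants
$\theta_0,\dots,\theta_{d-1}$ with invertible differences. There is a
circuit whose inputs are a polynomial $F\in R[X_1,\dots,X_m]$ of degree
less than $d$ in each variable and $N$ points of $R^m$, and whose outputs
are the values of $F$ at those points. It has size
$(128s^2)^mPN(\log 2N)^{O(1)}$ and depth $(\log 2N)^{O(1)}$.
\end{proposition}

\begin{proposition}\label{prop:comp}
Let $R$ be a commutative algebra over $\mathbb Q$ or over
$\mathbb Z/p^\ell$, with $p$ prime. There is an economical circuit that
computes $F(u)\bmod h$ from a monic $h\in R[x]$ of degree $n$ and
polynomials $u,F$ with $\deg u<n$ and $\deg F\le n$. The circuit depends
only on $n$ and on the base ring $\mathbb Q$ or $\mathbb Z/p^\ell$, and
the bounds depend only on $n$.
\end{proposition}

Both are proved in Subsection~\ref{proof-eval}.

\subsection{The Renormalization Operator}

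Keep the notation of Proposition~\ref{prop:eval}. Label the input points
as $a_i$, with $i\in\{0,\dots,d-1\}^m$, in any order. Let
$\theta_i=(\theta_{i_1},\dots,\theta_{i_m})$ be the grid point with the
same label. We work over the ring of jets
\[
 A=R[\epsilon]/(\epsilon^P)
\]
with the points
\[
 z_i=\theta_i+\epsilon\,(a_i-\theta_i)\in A^m .
\]
As a polynomial in $\epsilon$, the value $F(z_i)$ has degree at most
$m(d-1)<P$. The truncation loses nothing, and
\begin{equation}\label{sum}
 F(a_i)=\text{the sum of the coefficients of }F(z_i).
\end{equation}
The points $a_i$ may be in special position, or even equal. The jets
$z_i$ form a grid modulo $\epsilon$, so one can always interpolate at them.

A {\em cube} of side $k$, where $k\le d$ is a power of two, is a set of
labels that is a product of $m$ intervals of the form
$\{ck,\dots,ck+k-1\}$. A cube $Q$ of side $k\ge2$ is the disjoint union
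of $2^m$ cubes of side $k/2$, its {\em children}. For a polynomial $H$
over $A$, write
\[
 H|_Q=\bigl(H(z_i)\bigr)_{i\in Q}\in A^Q .
\]
Let $\B(b)$ be the module of polynomials over $A$ of degree less than $b$
in each variable.

Fix a cube $Q$ of side $k$, and put $\kappa=\lceil k/s\rceil$. Since
$4s\kappa\ge4k$, grouping the monomials of $H\in\B(4k)$ into blocks gives
\[
 H=\sum_{\nu}X^{\kappa\nu}H_\nu,\qquad
 \nu\in\{0,\dots,4s-1\}^m,\quad H_\nu\in\B(\kappa).
\]

\begin{definition}
Let $j\ge1$ and $b\le k+(s-1)(\kappa-1)$. A {\em table} for $Q$, of
{\em precision} $j$ and {\em width} $b$, consists of polynomials
$r_\nu\in\B(b)$, one for each $\nu$, and $e_C\in\B(b)$, one for each
child $C$, such that
\[
 r_\nu|_Q\equiv X^{\kappa\nu}|_Q,\qquad
 e_C|_Q\equiv\mathbf 1_C \pmod{\epsilon^j}.
\]
Here $\mathbf 1_C$ is the indicator vector of $C$. The right-hand sides
are the {\em targets} of the entries. The table is {\em exact} if $j\ge P$.
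\end{definition}

Given a table, we define the {\em renormalization} of $H\in\B(4k)$ by
\[
 \Ren_Q(H)=\sum_\nu r_\nu H_\nu .
\]
This operator is $A$-linear. Because $s(\kappa-1)<k$, it satisfies
\begin{equation}\label{ren}
 \Ren_Q(H)\in\B(b+\kappa-1)\subseteq\B(2k),\qquad
 \Ren_Q(H)|_Q\equiv H|_Q\pmod{\epsilon^j}.
\end{equation}

For a cube $\{i\}$ of side $1$ we always take the exact table
$r_\nu=z_i^\nu$, of width $1$. Its renormalization operator returns the
constant $H(z_i)$.

Evaluation runs down the tree of cubes, and interpolation runs up.
For $k=1$, put $\Ev_Q=\Ren_Q$, and let $\Int_Q(w)$ be the constant
polynomial $w$. For $k\ge2$, $H\in\B(4k)$ and $w\in A^Q$, put
\begin{align*}
 \Ev_Q(H)&=\bigl(\Ev_C(\Ren_Q H)\bigr)_{C},\\
 \Int_Q(w)&=\Ren_Q\Bigl(\sum_C e_C\,\Int_C(w_C)\Bigr),
\end{align*}
where $C$ ranges over the children and $w_C$ is the part of $w$ indexed
by $C$.

\begin{lemma}\label{lem:tree}
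Assume that all cubes strictly inside $Q$ have exact tables, and that $Q$
has a table of precision $j$ and width $b$. Then $\Ev_Q$ and $\Int_Q$ are
well defined and $A$-linear, $\Int_Q(w)\in\B(b+\kappa-1)$, and
\[
 \Ev_Q(H)\equiv H|_Q,\qquad \Int_Q(w)|_Q\equiv w\pmod{\epsilon^j}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
We use induction on $k$, the case $k=1$ being clear. By (\ref{ren}),
$\Ren_Q H$ lies in $\B(2k)$, which is the domain of $\Ev_C$ for each
child $C$. The children evaluate it exactly, and (\ref{ren}) gives the
first congruence.

By induction, $\Int_C(w_C)$ lies in $\B(k)$ and has the values $w_C$ on
$C$. Since $e_C\in\B(2k)$, the sum $S=\sum_Ce_C\Int_C(w_C)$ lies in
$\B(4k)$. At a point $z_i$ with $i\in Q$, every term vanishes modulo
$\epsilon^j$ except that of the child containing $i$, and this term is
congruent to $w_i$. Now apply (\ref{ren}) to $S$.
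\end{proof}

\subsection{The Iteration}

Lifting a table by one order at a time would take $P$ rounds, and our
choice of $P$ will exceed every power of $\log N$. Instead, we let the
table correct itself.

\begin{lemma}\label{lem:newton}
In the situation of Lemma~\ref{lem:tree}, assume $k\ge2$ and
$b\le k+(s-2)(\kappa-1)$. Replace simultaneously each entry $t$ of the
table of $Q$, with target $w$, by
\begin{equation}\label{newton}
 t+\Int_Q\bigl(w-t|_Q\bigr),
\end{equation}
where $\Int_Q$ uses the old table. The result is a table of precision
$2j$ and width $b+\kappa-1$. Moreover $t|_Q=(\Ev_C(t))_C$, so the residual
is computed exactly from the tables of smaller cubes.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:newton}]
The residual $\delta=w-t|_Q$ can be written as $\epsilon^j\delta'$.
By linearity and Lemma~\ref{lem:tree},
\[
 \Int_Q(\delta)|_Q=\epsilon^j\Int_Q(\delta')|_Q
 \equiv\delta\pmod{\epsilon^{2j}} .
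\]
This gives the precision, and the same lemma gives the width. The last
assertion holds because $t\in\B(2k)$.
\end{proof}

Notice the role of the operator $\Ren_Q$ inside $\Int_Q$. With it, a step
adds less than $k/s$ to the width. Hence all the iterates stay in
$\B(2k)$, where the children can evaluate them.

\begin{algorithm}[!ht]
\caption{Evaluate ($F$, $(a_i)$)}
\label{alg:eval}
\begin{algorithmic}
\STATE Form the jets $z_i$ and the exact tables of the cubes of side $1$
\FOR{$k=2,4,\dots,d$}
  \FORALL{cubes $Q$ of side $k$, in parallel}
    \STATE Compute the targets of $Q$
    \STATE Interpolate them modulo $\epsilon$ on the grid $(\theta_i)_{i\in Q}$
    \STATE \COMMENT{This is a table of precision $1$ and width $k$.}
    \STATE Apply step (\ref{newton}) to the table, $s-1$ times
  \ENDFOR
\ENDFOR
\STATE Compute $\Ev_Q(F)$ for the cube $Q$ of side $d$
\STATE \textbf{return} the sum of the coefficients of each coordinate
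\end{algorithmic}
\end{algorithm}

\subsection{Proof of Propositions~\ref{prop:eval} and~\ref{prop:comp}}
\label{proof-eval}

\begin{proof}[Proof of Proposition~\ref{prop:eval}]
We analyze Algorithm~\ref{alg:eval}. By Lemma~\ref{lem:newton} and
induction on $k$, each table ends with width $k+(s-1)(\kappa-1)$ and
precision $2^{s-1}\ge P$. So it is exact, and the output is correct by
Lemma~\ref{lem:tree} and (\ref{sum}). There are no tests, and only
constants are inverted.

In this proof $\softO$ hides powers of $\log 2N$. Each of $m$, $s$ and
$\log d$ is $O(\log 2N)$. Hence the logarithms of all the sizes below are
$O(\log^2 2N)$.

By Kronecker substitution, a product of two elements of $\B(4k)$ is a
univariate product over $R$ of length at most $2P(8k)^m$. The operator
$\Ren_Q$ takes $(4s)^m$ such products, and the sum in $\Int_Q$ takes $2^m$
more. A call of $\Ev_Q$ or $\Int_Q$ visits each cube inside $Q$ once, and
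the cubes of a given side have total cardinality $k^m$. Such a call
therefore has size
\[
 \softO\bigl((32s)^mPk^m\bigr).
\]
Its depth is $(\log 2N)^{O(1)}$, since the children are treated in
parallel and sums are formed by balanced trees.

A table has at most $2(4s)^m$ entries. Each target costs $\softO(Pk^m)$
by repeated squaring. Its interpolation modulo $\epsilon$ applies a
constant $k\times k$ matrix along each of the $m$ axes, at cost
$O(mk^{m+1})=O(Pk^m)$ and depth $O(m\log k)$. Each of the $s-1$ steps
takes one evaluation and one interpolation per entry. So the table of $Q$
costs $\softO((128s^2)^mPk^m)$, and summing over all cubes gives the
stated size.

Finally, there are $\log d$ values of $k$, with $s-1$ steps for each.
Every step has polylogarithmic depth, and so does the whole circuit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
For bounded $n$ use Horner's rule. Otherwise let
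$m=\lceil\sqrt{\log n/\log\log n}\,\rceil$, and let $d$ be the least power
of two with $d^m>n$. Then $d\le2n^{1/m}$, $N\le2^mn$ and $s=O(\log n)$.
Hence each of $md$, $N/n$ and $(128s^2)^m$ is
$2^{O(\sqrt{\log n\log\log n})}$.

We need $M=mdn$ nodes with invertible differences. Over $\mathbb Q$, or
when $p\ge M$, take $0,\dots,M-1$. Otherwise choose a monic integer
polynomial $\pi$ of degree $c=\lceil\log_pM\rceil$ that is irreducible
modulo $p$, and work in $R[\zeta]/(\pi)$. As nodes take polynomials in
$\zeta$ of degree less than $c$ with coefficients in $\{0,\dots,p-1\}$.
Their differences are units of the local ring
$(\mathbb Z/p^\ell)[\zeta]/(\pi)$. An operation in the extension takes
$O(c^2)$ operations in $R$, which does not affect the bounds.

Expand the exponents of $F$ in base $d$. This gives a polynomial
$\widehat F$, of degree less than $d$ in each of $m$ variables, with
\[
 F(y)=\widehat F\bigl(y,y^d,\dots,y^{d^{m-1}}\bigr).
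\]
Compute $u_j=u^{d^j}\bmod h$ for $j<m$ by $O(\log n)$ squarings. The
polynomial
\[
 H(x)=\widehat F\bigl(u_0(x),\dots,u_{m-1}(x)\bigr)
\]
is congruent to $F(u)$ modulo $h$ and has degree less than $M$. Evaluate
the $u_j$ at the nodes. The values of $H$ at the nodes then come from
$\lceil M/N\rceil\le md$ parallel calls of Proposition~\ref{prop:eval}.
Interpolate $H$ and reduce it modulo $h$.
\end{proof}

\section{Computation of the Graeffe Transform}
\label{transform}

\subsection{Algorithm and Main Statements}

From now on $K$ has characteristic zero or greater than $n$, or else
$K=\mathbb F_q=\mathbb F_p[\xi]/(\varphi)$. In the finite case we lift
$\varphi$ to a monic integer polynomial and put
$W=\mathbb Z[\xi]/(\varphi)$. This is a domain of characteristic zero with
$W/pW=K$.

Over $\mathbb F_q$ we temporarily admit some additional gates: $p$-th
roots in $K$, lifting to and reduction from $W/p^\ell W$ with
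$\ell=O(\log^2 n)$, ring operations in $W/p^\ell W$, and exact division
of the coordinates of an element by a power of $p$. Every gate, old or
new, has a Boolean circuit of size $(\log nq)^{O(1)}$. Thus an economical
network in this sense gives a Boolean circuit with the bounds of
Theorem~\ref{finite}.

Write $\mu_\alpha(h)$ for the multiplicity of $\alpha$ as a root of $h$.
For monic $h$, define
\[
 \Split(h,u)=\prod_{\alpha:\ h(\alpha)=u(\alpha)=0}(x-\alpha)^{\mu_\alpha(h)} .
\]
If $h$ has no multiple root, then $\Split(h,u)=\gcd(h,u)$.

\begin{proposition}\label{prop:transform}
For monic $h$, and $h,u,F\in K[x]$ of degree at most $n$, both $\G(h,u)$
and $F(u)\bmod h$ are computed by economical networks.
\end{proposition}

\begin{proposition}\label{prop:split}
For such $h$ and $u$, Algorithm~\ref{alg:split} computes $\Split(h,u)$
and is economical.
\end{proposition}

\begin{algorithm}[!ht]
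\caption{Split ($h$, $u$)}
\label{alg:split}
\begin{algorithmic}
\STATE $\chi\leftarrow\G(h,u)$
\STATE Write $\chi=y^j\psi$ with $\psi(0)\ne0$
\STATE $\eta\leftarrow\bigl(1-\psi(u)/\psi(0)\bigr)\bmod h$
\STATE $h_1\leftarrow y^{-j}\,\G(h,\,x\eta)$
\STATE \textbf{return} $h(x)/h_1(x)$
\end{algorithmic}
\end{algorithm}

\subsection{The Tangent at the Corner}

Here is an interpretation of the polynomial $\eta$. Give $K$ the trivial
absolute value. The Newton diagram of $\chi$ is then a horizontal segment
whose left corner is the index $j$. This corner separates the roots of
$h$ where $u$ vanishes from the others.

Push the $1$-jet $u+\epsilon uv$ through the transform, for a polynomial
$v$. With $\epsilon^2=0$,
\[
 \chi+\epsilon\dot\chi
 =y^j\prod_{u(\alpha_i)\ne0}
   \bigl(y-u(\alpha_i)(1+\epsilon v(\alpha_i))\bigr).
\]
The coefficients at the corner therefore satisfy
\[
 \frac{\dot\chi_j}{\chi_j}=\sum_{u(\alpha_i)\ne0}v(\alpha_i).
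\]
This is an exact analogue of the recovery formulas in
\cite[Section 4]{MZ}. Trying $v=x,\dots,x^n$ separately would cost too
much. The right-hand side equals $\Tr(\eta v)$, so the single polynomial
$\eta$ holds all these tangents at once.

\begin{proof}[Proof of Proposition~\ref{prop:split}]
The integer $j$ counts, with multiplicity, the roots of $h$ at which $u$
vanishes. At such a root, $\eta$ takes the value $1-\psi(0)/\psi(0)=0$.
At any other root $\alpha$ of $h$, the element $u(\alpha)$ is a root of
$\psi$, so $\eta(\alpha)=1$. Therefore
\[
 \G(h,x\eta)=y^j\prod_{u(\alpha_i)\ne0}(y-\alpha_i),
\]
and the output is correct. The algorithm takes two transforms, one
composition and some standard operations. It is economical by
Proposition~\ref{prop:transform}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:transform}}

\begin{proof}
First reduce $u$ modulo $h$. If $\deg h=n-c$ with $c>0$, work modulo
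$x^ch$. The composition can be reduced modulo $h$ afterwards, and the
transform acquires the known factor $(y-u(0))^c$. So we may assume that
$\deg h=n$. The composition is now given by Proposition~\ref{prop:comp}.

Suppose that the characteristic is zero or greater than $n$. The
numbers $\Tr(x^i)$ for $i<n$ are coefficients of the expansion of $h'/h$
at infinity. Hence Proposition~\ref{prop:comp} gives an economical
circuit for
\[
 \Tr\bigl(F(u)\bigr)=\sum_{i=0}^nF_i\,\sigma_i,
 \qquad \sigma_i=\Tr(u^i).
\]
This is an identity in the indeterminates $F_i$, because the circuit is
correct over every algebra over its base ring. By the theorem of Baur and
Strassen \cite{BS}, all partial derivatives of a circuit with one output
are computed with a constant multiple of its size. Their construction
traverses the circuit backwards. If the contributions to each gate are
added by a balanced tree, the depth is multiplied by at most a constant
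times the logarithm of the size. So $\sigma_1,\dots,\sigma_n$ have an
economical circuit.

The reversal $E(y)=\prod_i(1-u(\alpha_i)y)$ of the transform satisfies
$yE'/E=-\sum_{i\ge1}\sigma_iy^i$. Let $E_k$ be its truncation modulo
$y^k$, so that $E_1=1$. Write $E=E_k(1+\Delta)$, where
$\Delta\equiv0\pmod{y^k}$. Then
\[
 \frac{yE'}{E}-\frac{yE_k'}{E_k}=\frac{y\Delta'}{1+\Delta}
 \equiv y\Delta'\pmod{y^{2k}},
\]
that is,
\begin{equation}\label{delta}
 i\,\Delta_i=-\sigma_i-[y^i]\,\frac{yE_k'}{E_k},
 \qquad k\le i<\min(2k,n+1).
\end{equation}
Thus standard operations and divisions by integers $i\le n$ double the
number of known coefficients. After $r=\lceil\log(n+1)\rceil$ steps we
have $E$.

It remains to treat $K=\mathbb F_q$ with $p\le n$. Lift $h$ and $u$ to
$W[x]$, keeping $h$ monic. The corresponding $E$, $E_k$, $1/E_k$ and
$\Delta$ all have coefficients in $W$, and $E$ reduces modulo $p$ to the
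polynomial we want. Put $a=\lfloor\log_pn\rfloor$ and $\ell=ra+1$. The
circuit for the $\sigma_i$ has no divisions, so we can run it over
$W/p^\ell W$.

Suppose that $E_k$ is known modulo $p^{\ell'}$, with $a<\ell'\le\ell$.
Then (\ref{delta}) gives $i\Delta_i$ modulo $p^{\ell'}$. The $p$-adic
valuation of $i$ is at most $a$, and $W$ is free over $\mathbb Z$. So we
obtain $\Delta_i$, and with it the next truncation of $E$, modulo
$p^{\ell'-a}$. After $r$ steps $E$ is known modulo $p^{\ell-ra}=p$.
\end{proof}

\section{Recovering the Multiplicities}
\label{multiplicities}

\subsection{The Layers of a Polynomial}

The polynomial $\Split(f,g)$ has the same roots as $\gcd(f,g)$, but it
has the multiplicities of $f$. To correct them, we cut both inputs into
squarefree pieces.

\begin{definition}
For monic $f$ and $j\ge1$, the $j$-th {\em layer} of $f$ is
\[
 L_j(f)=\prod_{\alpha:\ \mu_\alpha(f)\ge j}(x-\alpha).
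\]
We call $f$ {\em tame} if $K$ has characteristic zero, or if all the
multiplicities of $f$ are smaller than the characteristic.
\end{definition}

If $\deg f\le n$, then
\begin{equation}\label{layers}
 f=\prod_{j=1}^nL_j(f),\qquad L_{j+1}(f)\mid L_j(f),\qquad
 \deg L_j(f)\le n/j .
\end{equation}
The last bounds do not depend on $f$, and their sum is $O(n\log n)$. So a
network can reserve room for all the layers in advance. Since layers
have no multiple roots,
\begin{equation}\label{meet}
 L_j\bigl(\gcd(f,g)\bigr)=\gcd\bigl(L_j(f),L_j(g)\bigr)
 =\Split\bigl(L_j(f),L_j(g)\bigr).
\end{equation}

\begin{lemma}[Tame case]\label{lem:tame}
The layers of a tame monic polynomial of degree at most $n$ lie in $K[x]$
and are computed by an economical network.
\end{lemma}

\begin{lemma}[Finite fields]\label{lem:wild}
If $K$ is finite, the same holds for every monic polynomial of degree at
most $n$.
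\end{lemma}

The proofs are in Subsection~\ref{proof-lemmas}. The first rests on the
fact that differentiation lowers each multiplicity by exactly one. This
fails in small characteristic.

\begin{example}
Over $\mathbb F_2$, let $f=x^5+x^2$. Then $f'=x^4$, so
$\Split(f',f)=x^4$ does not even divide $f$. Instead we shall write
$f=f_0^2+xf_1^2$, with $f_0=x$ and $f_1=x^2$. Dividing $f$ by
$\gcd(f_0,f_1)^2$ leaves the tame polynomial $x^3+1$.
\end{example}

\subsection{The Main Algorithm}

\begin{algorithm}[!ht]
\caption{GCD ($n$, $f$, $g$)}
\label{alg:gcd}
\begin{algorithmic}
\STATE Compute the layers of $f$ and of $g$
\FORALL{$j\le n$, in parallel}
  \STATE $D_j\leftarrow\Split(L_j(f),L_j(g))$, with degree bound $\lfloor n/j\rfloor$
\ENDFOR
\STATE $D\leftarrow D_1D_2\cdots D_n$
\STATE $\bar f\leftarrow f/D$; \ $\bar g\leftarrow g/D$
\STATE \COMMENT{Now $\bar f$ and $\bar g$ are coprime, so $\chi(0)\ne0$ below.}
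\STATE $\chi\leftarrow\G(\bar f,\bar g)$; \ $\Psi\leftarrow(\chi-\chi(0))/y$
\STATE $V\leftarrow-\Psi(\bar g)/\chi(0)\bmod\bar f$
\STATE $U\leftarrow(1-V\bar g)/\bar f$
\STATE \textbf{return} $D,U,V$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{finite}]
Under the hypothesis of Theorem~\ref{main}, both inputs are tame. So the
first line of Algorithm~\ref{alg:gcd} is economical by
Lemma~\ref{lem:tame} or Lemma~\ref{lem:wild}. The calls of $\Split$ have
degree bounds adding up to $O(n\log n)$, and their outputs are multiplied
along a balanced tree. By (\ref{layers}) and (\ref{meet}), the product is
$D=\gcd(f,g)$. Its degree is read by zero tests.

The Cayley--Hamilton theorem gives
$\bar g\,\Psi(\bar g)+\chi(0)\equiv0\pmod{\bar f}$. Hence
$V\bar g\equiv1\pmod{\bar f}$, the division defining $U$ is exact, and
$Uf+Vg=D$. (If $\bar f=1$, then $V=0$ and $U=1$.) These steps are
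economical by Proposition~\ref{prop:transform}.

The resultant is $(-1)^{\deg f}\G(f,g)(0)$. The squarefree decomposition
is $f=\prod_j\bigl(L_j(f)/L_{j+1}(f)\bigr)^j$.

Over $\mathbb F_q$, replace each gate by a Boolean circuit of size
$(\log nq)^{O(1)}$. If $q$ is fixed, an arithmetic network converts
between field elements and bits with a bounded number of tests and
selections. This gives the last assertion of Theorem~\ref{finite}.
\end{proof}

\subsection{Proof of Lemmas~\ref{lem:tame} and~\ref{lem:wild}}
\label{proof-lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
Write $L_j=L_j(f)$ and $\mu_\alpha=\mu_\alpha(f)$. If $f=1$, all layers
are $1$. Otherwise tameness implies that $f'\ne0$ and that
$\mu_\alpha(f')=\mu_\alpha-1$ at each root $\alpha$ of $f$. If $c$ is the
leading coefficient of $f'$, it follows that
\[
 S=\Split(f'/c,f)=\prod_{f(\alpha)=0}(x-\alpha)^{\mu_\alpha-1}.
\]
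Hence $L_1=f/S$. Put $w=f'/S$. From
$w/L_1=f'/f=\sum_\alpha\mu_\alpha/(x-\alpha)$ we get, for every integer
$i$ and every root $\alpha$ of $f$,
\begin{equation}\label{yun}
 (w-iL_1')(\alpha)=(\mu_\alpha-i)\,L_1'(\alpha),
 \qquad L_1'(\alpha)\ne0 .
\end{equation}
This is the identity behind Yun's sequential algorithm \cite{YUN}.

We proceed in rounds $k=1,2,4,\dots$, with $k<n$. At the start of round
$k$ the layer $L_k$ is known. Compute
\[
 u_j=\prod_{i=k}^{j-1}(w-iL_1')\bmod L_k,
 \qquad k<j\le\min(2k,n).
\]
Let $\alpha$ be a root of $L_k$, so that $\mu_\alpha\ge k$. If
$\mu_\alpha<j$, then $u_j(\alpha)=0$ by (\ref{yun}). If $\mu_\alpha\ge j$,
each integer $\mu_\alpha-i$ lies strictly between $0$ and $\mu_\alpha$.
By tameness it is nonzero in $K$, so $u_j(\alpha)\ne0$. Therefore
\[
 L_j=L_k/\Split(L_k,u_j).
\]

Reducing $w$ and $L_1'$ modulo $L_k$ costs $\softO(n)$. The $u_j$ are
prefix products, so they take $\softO(k)$ multiplications modulo $L_k$,
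in $O(\log 2k)$ stages. They are followed by at most $k$ parallel calls
of $\Split$. These multiplications and calls all have degree bound
$n/k$. Thus each round is economical, and there are at most
$\lceil\log n\rceil$ rounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wild}]
If $n<p$, Lemma~\ref{lem:tame} applies. Assume $n\ge p$. Taking $p$-th
roots of the coefficients, write
\begin{equation}\label{sections}
 f=\sum_{r=0}^{p-1}x^rf_r^{\,p},\qquad \deg f_r\le n/p .
\end{equation}
Such an expansion exists and is unique for every polynomial over the
algebraic closure of $K$. Consequently, for a polynomial $c$ over that
closure, $c^p$ divides $f$ if and only if $c$ divides every $f_r$.
Indeed, one direction is clear, and for the other we expand $f/c^p$ as
in (\ref{sections}) and multiply back by $c^p$.

Let $D=\gcd(f_0,\dots,f_{p-1})$ and $T=f/D^p$. Taking for $c$ the powers
of $x-\alpha$, we find
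\begin{equation}\label{digits}
 \mu_\alpha(f)=p\,\mu_\alpha(D)+\mu_\alpha(T),
 \qquad 0\le\mu_\alpha(T)<p .
\end{equation}
In particular, $T$ is tame. The algorithm has four steps.

\medskip
{\em Step 1.} Replace any zero $f_r$ by a nonzero one, and make them all
monic. This does not change $D$. Compute their layers by $p$ recursive
calls, in parallel, with degree bound $\lfloor n/p\rfloor$.

\medskip
{\em Step 2.} For each $j\le n/p$, compute $L_j(D)=\gcd_rL_j(f_r)$ by a
balanced tree of $p-1$ calls of $\Split$. Their degree bounds add up to
at most $\sum_jp\cdot n/(pj)=O(n\log n)$. Multiply the layers to get $D$.
Observe that the layers of $D$ have been found without any further
recursive call.

\medskip
{\em Step 3.} Compute $T$, and then its layers by Lemma~\ref{lem:tame}.

\medskip
{\em Step 4.} For $1\le j\le n$, write $j=pa+b$ with $0\le b<p$. By
(\ref{digits}), $\mu_\alpha(f)\ge j$ holds exactly when either
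$\mu_\alpha(D)\ge a+1$, or else $\mu_\alpha(D)\ge a$ and
$\mu_\alpha(T)\ge b$. Hence
\[
 L_j(f)=
 \begin{cases}
  L_a(D) & \text{if } b=0,\\
  \lcm\bigl(L_1(D),\,L_b(T)\bigr) & \text{if } a=0,\\
  \lcm\bigl(L_{a+1}(D),\,\gcd(L_a(D),L_b(T))\bigr) & \text{if } a,b\ge1 .
 \end{cases}
\]
The arguments are squarefree, so each $\gcd$ or $\lcm$ takes one call of
$\Split$ and standard operations. In the second case the degree bounds
are $n/b$, with sum $O(n\log n)$.

In the third case, $L_b(T)$ is too long to be read once for every $a$.
We first reduce it modulo $L_k(D)$, for every power of two $k\le n/p$.
This costs $\softO(n/b)$ for each $b$, hence $\softO(n)$ in all. Given
$a$, let $k$ be the largest power of two not exceeding it. Since $L_a(D)$
divides $L_k(D)$, we may replace $L_b(T)$ by the corresponding remainder
in $\Split(L_a(D),L_b(T))$. The degree bound for the pair $(a,b)$ becomes
$n/(pk)\le2n/(pa)$. The sum over all pairs is again $O(n\log n)$.

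\medskip
Steps 2 to 4 are therefore economical. The recursion has $O(\log n)$
levels. The calls at any one level are independent, and their degree
bounds add up to at most $n$. So the whole computation is economical.
\end{proof}

\section{Final Remarks}

\begin{itemize}
\item Over an infinite field of small characteristic, the obstruction is
the division by $i$ in (\ref{delta}). We avoided it by lifting, and we do
not know how to simulate the lift cheaply with field operations alone.
For a perfect field with $p$-th root gates, an economical network for
$\G$ would suffice, since the proofs of Proposition~\ref{prop:split} and
of Section~\ref{multiplicities} would apply unchanged.

\item The only step whose size is not $\softO(n)$ is
Proposition~\ref{prop:comp}. A composition circuit of size $\softO(n)$
and polylogarithmic depth would give those same bounds in
Theorem~\ref{main}.

\item The algorithm does not produce the intermediate Euclidean
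remainders. Our method leaves open the corresponding problem for Pad\'e
approximation and for general Toeplitz systems.

\item The result is asymptotic. The factor $(128s^2)^m$ is large for
degrees met in practice, and the algorithm has not been implemented.
\end{itemize}

\end{document}
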